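# Real rank zero does not force regularity: the dichotomy, separativity and comparison problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every separable unital C\*-algebra embeds in one of real rank zero without creating new Cuntz comparisons between its elements. The larger algebra can be taken simple if the given one is. Hence there is a simple C\*-algebra of real rank zero with both an infinite and a nonzero finite projection. This answers Rørdam's dichotomy question negatively, as well as the separativity problem for real rank zero C\*-algebras and for exchange rings. We also disprove Zhang's $K_1$-surjectivity conjecture. Finally, we construct a simple monotracial C\*-algebra of real rank zero and stable rank one without strict comparison.

## 1. Introduction

Gong, Jiang, Li and Pasnicu [GJLP] proved that an AH algebra with the ideal property and no dimension growth can be rewritten using spectra of dimension at most three. This extends the reduction theorems of Dadarlat and Gong for real rank zero. Behind these results lies a basic question: how much regularity does an abundance of projections force by itself?

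The main notion of abundance is *real rank zero*: the invertible self-adjoint elements are dense in the self-adjoint elements [BP]. Write $V(B)$ for the monoid of Murray–von Neumann classes of projections over $B$. The question has five well-known forms.

1. **Dichotomy.** Is a simple C\*-algebra of real rank zero either stably finite or purely infinite? See [R1, §7] and [STW, Problem XXIX].
2. **Separativity.** If $B$ has real rank zero, does $2a=a+b=2b$ imply $a=b$ in $V(B)$? The same is asked of all exchange rings. See [AGOP] and [STW, Problem LX(1)].
3. **Stable rank.** Does a stably finite simple C\*-algebra of real rank zero have stable rank one? See [AGOP, §7].
4. **Zhang's conjecture.** If $B$ is unital of real rank zero, is $U(B)\to K_1(B)$ surjective? See [AGOR, §3] and [STW, Problem LX(2)].
5. **Comparison.** Does every simple C\*-algebra of real rank zero have strict comparison? See [ABCPV, Chapter 1].

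### Previously known results

Without real rank zero, all five properties fail for simple C\*-algebras, by work of Villadsen [V1, V2, V3] and Rørdam [R1]. None of their counterexamples was known to have real rank zero, and Rørdam showed that his nuclear example does not [R2].

With real rank zero, the known results were positive:

- Riesz decomposition holds [Z], and so does $K_1$-injectivity [L, Lemma 2.2].
- Separativity implies positive answers to 1, 3 and 4 [AGOP, AGOR].
- The corona factorization property implies the dichotomy [OPR].

Wehrung [W] showed that abstract refinement monoids can be non-separative and perforated, but the monoids needed for counterexamples had not been realized by algebras. The September 2026 monograph [ABCPV] lists 1, 2 and 5 as open.

### New results

**Theorem A.** Every separable unital C\*-algebra $A$ embeds unitally in a separable C\*-algebra $B$ of real rank zero such that:

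1. $\mathrm{Cu}(A)\to\mathrm{Cu}(B)$ is an order embedding, and $V(A)\to V(B)$ is injective;
2. finite projections over $A$ remain finite over $B$;
3. $\mathrm{sr}(B)\ge \mathrm{sr}(A)$;
4. every unitary in $M_k(B)$ is homotopic to one in $M_k(A)$, and $K_1(A)\to K_1(B)$ is an isomorphism.

If $A$ is simple, then $B$ can be chosen simple.

**Theorem B.** Every separable, simple, unital, stably finite C\*-algebra $A$ embeds unitally in a separable simple C\*-algebra $B$ of real rank zero and stable rank one such that $K_0(A)\to K_0(B)$ is an order embedding. If $A$ has a unique tracial state, then $B$ can be chosen to have a unique tracial state.

It follows that all five questions have negative answers.

**Corollary C.** For each item below there is a separable, simple, unital C\*-algebra $B$ of real rank zero with the stated property.

1. $B$ contains an infinite projection and a nonzero finite projection.
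2. $V(B)$ is not separative. In particular, $B$ is a non-separative simple exchange ring.
3. $B$ is stably finite and $\mathrm{sr}(B)\ge n$, for any prescribed $n$.
4. $U(B)\to K_1(B)$ is not surjective.
5. $B$ has stable rank one and a unique tracial state, but $K_0(B)$ is not weakly unperforated and $B$ fails strict comparison.

The algebras are built by universal constructions, and we do not claim that they are nuclear or exact. The nuclear and AH versions of these questions, including [STW, Problem XXX], are not settled here. Neither is separativity for von Neumann regular rings.

### Method

We freely adjoin a projection that cuts the spectrum of a given self-adjoint element. The main step, Theorem 4.1, eliminates this projection from any left-invertible expression. Section 5 then passes to a simple quotient for which the elimination still works.

Building examples by free adjunction follows Bergman [Be] and Wehrung [W]. The elimination combines three classical tools: linearization of noncommutative polynomials, the convexity argument known in control theory as the S-procedure, and triangular factorization of scalar matrices.

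## 2. Reflecting inclusions

Algebras, inclusions, homomorphisms and representations are unital unless stated otherwise. Matrices may be rectangular. We often omit a representation from the notation.

We repeatedly use the following fact.

> **(F)** A matrix $c$ over $A$ is left invertible if and only if $c^*c$ is invertible, if and only if $c$ is injective in every representation of $A$.

Indeed, if $c^*c\in M_k(A)$ is not invertible, some state vanishes on it. Its GNS representation is the $k$-fold amplification of a representation of $A$, and $c$ kills the cyclic vector. The other implications are immediate. In particular, left invertibility does not depend on the ambient C\*-algebra.

**Definition 2.1.** An inclusion $A\subseteq B$ is *reflecting* if the following holds. Suppose $c,d,e$ are matrices over $A$, $z$ is a matrix over $B$, and $c+dze$ is left invertible. Then there is a norm-continuous path $(z_t)_{t\in[0,1]}$ of matrices over $B$ such that $z_0=z$, the matrix $z_1$ is over $A$, and every $c+dz_te$ is left invertible.

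**Lemma 2.2.** Compositions of reflecting inclusions are reflecting. Suppose $D=\varinjlim D_j$, each $A\subseteq D_j$ is reflecting, and the connecting maps fix $A$. (They need not be injective.) Then $A\subseteq D$ is reflecting.

*Proof.* For compositions, concatenate paths. For limits, left invertibility is an open condition, so we may first move $z$ along a short segment to the image of a matrix $z'$ over some $D_j$. After increasing $j$, the matrix $c+dz'e$ is left invertible over $D_j$. Choose a path there and map it to $D$. ∎

**Proposition 2.3.** Let $A\subseteq B$ be reflecting.

(a) $\mathrm{Cu}(A)\to\mathrm{Cu}(B)$ is an order embedding.

(b) $V(A)\to V(B)$ is injective, finite projections over $A$ remain finite, and every unitary in $M_k(B)$ is homotopic to one in $M_k(A)$.

(c) $\mathrm{sr}(A)\le\mathrm{sr}(B)$.

*Proof.* (a) Let $a,b\in M_k(A)_+$ with $a\precsim b$ over $B$. Fix $\varepsilon>0$ and put $g=(\varepsilon-a)_+$ and $f=(a-\varepsilon)_+$. Choose $z\in M_k(B)$ with $\|z^*bz-a\|<\varepsilon$. Since $g+a\ge\varepsilon$, the element $g+z^*bz$ is invertible. That is, the column $\binom{g^{1/2}}{b^{1/2}z}$ is left invertible.

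Hence there are $z_1\in M_k(A)$ and $\delta>0$ with $g+z_1^*bz_1\ge\delta$. As $fg=0$, we get $\delta f^2\le fz_1^*bz_1f$. So $(a-\varepsilon)_+\precsim b$ over $A$ for every $\varepsilon$, and $a\precsim b$ over $A$.

Now let $a,b\in(A\otimes\mathcal K)_+$ with $a\precsim b$ over $B$. For each $\varepsilon>0$ there is $\delta>0$ with $(a-\varepsilon)_+\precsim(b-\delta)_+$ over $B$. These cut-downs are Cuntz equivalent over $A$ to finite matrices, so the previous case applies.

(b) Let $p,q\in M_k(A)$ be projections, and let $z\in M_k(B)$ satisfy $z^*z=p$ and $zz^*\le q$. The column $\binom{1-p}{qz}$ is an isometry. Take a path $z_t$ as in Definition 2.1 and put $w_t=qz_tp$. Then $w_t^*w_t$ is invertible in $pM_k(B)p$.

The partial isometries $v_t=w_t(w_t^*w_t)^{-1/2}$ join $z$ to $v_1\in M_k(A)$, and satisfy $v_t^*v_t=p$ and $v_tv_t^*\le q$. The projections $q-v_tv_t^*$ vary continuously, so they are all zero or all nonzero. This proves injectivity on $V(A)$. The cases $p=q$ and $p=q=1$ give the other two assertions.

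(c) By [HV], $\mathrm{sr}(B)\le n$ if and only if, for each left-invertible column $\binom ce$ with $c\in M_{n,1}(B)$ and $e\in B$, there is $z\in M_{n,1}(B)$ with $c+ze$ left invertible. This condition passes from $B$ to $A$ by definition. ∎

## 3. Adjoining a polar part

Let $x\in A$ have polar decomposition $x=v|x|$ in $A^{**}$. For $r>0$ put
$$x_r=v(|x|-r)_+\in A .$$
Then $|x_r|=(|x|-r)_+$ and $\|x-x_r\|\le r$. We treat two cases in parallel.

- **Case S.** Here $x=x^*$. An element $s$ is *admissible for $(x,r)$* if it is a self-adjoint unitary and $s|x_r|=x_r$.
- **Case U.** Here $A$ is finite and $x$ is arbitrary. An element $s$ is *admissible for $(x,r)$* if it is a unitary and $s|x_r|=x_r$.

Let $D(x,r)$ be the universal C\*-algebra generated by $A$ and an admissible element $s$. Its representations are the pairs $(\pi,S)$ consisting of a representation of $A$ and an admissible operator. In $D(x,r)$,
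$$x_r+rs=s(|x_r|+r)\ \text{ is invertible and lies within $2r$ of $x$.}\tag{3.1}$$
In Case S this element is self-adjoint.

In this section and the next, write $h=x_r$ and $D=D(x,r)$. The contraction $y=v\min(|x|/r,1)$ belongs to $A$, is self-adjoint in Case S, and satisfies
$$y|h|=h,\qquad h^*y=|h|.\tag{3.2}$$
In Case S put $P=(1+s)/2$. The relation $s|h|=h$ is then equivalent to
$$Ph_+=h_+,\qquad Ph_-=0.\tag{3.3}$$

**Lemma 3.1.** Let $A$ be represented on $H$, and let $\xi,\eta\in H^n$.

(S) In Case S, suppose $h_-\xi_i=0$, $h_+\eta_i=0$ and $\langle\xi_j,\eta_i\rangle=0$ for all $i,j$. Then some admissible $S\in B(H)$ satisfies $S\xi_i=\xi_i$ and $S\eta_i=-\eta_i$ for all $i$.

(U) In Case U, suppose $|h|\xi_i=h^*\eta_i$ and $\langle\xi_j,\xi_i\rangle=\langle\eta_j,\eta_i\rangle$ for all $i,j$. Then, after adding another representation as a direct summand, some admissible $S$ satisfies $S\xi_i=\eta_i$ for all $i$.

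In particular, $A\to D$ is injective in both cases.

*Proof.* (S) The subspaces $h_+H+\operatorname{span}\{\xi_i\}$ and $h_-H+\operatorname{span}\{\eta_i\}$ are orthogonal. Let $S$ be $1$ on the closure of the first and $-1$ on its orthogonal complement.

(U) The hypotheses say that
$$|h|\zeta+\sum\lambda_i\xi_i\ \longmapsto\ h\zeta+\sum\lambda_i\eta_i$$
is a well-defined isometry. If $h$ is invertible, it is already a unitary on $H$.

Otherwise, since $A$ is finite, neither $h$ nor $h^*$ is left invertible. By (F), there is a representation $\rho$ in which both have nonzero kernel. Add $\kappa$ copies of $\rho$, where $\kappa$ is an infinite cardinal at least $\dim H$ and $\dim H_\rho$, and define the isometry by the same formula on the enlarged space. The orthogonal complements of its domain and range both have dimension $\kappa$, so it extends to a unitary.

For injectivity, take a faithful representation and $\xi=\eta=0$. ∎

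Call a matrix over $D$ *polynomial* if its entries lie in the \*-algebra generated by $A$ and $s$. Such matrices are dense.

**Lemma 3.2.** Every polynomial matrix can be written as
$$z(T)=Z_0+Z_1T(1-NT)^{-1}Z_2,\tag{3.4}$$
where $Z_0,Z_1,Z_2$ are matrices over $A$ and $N\in M_n(A)$ is strictly lower triangular. In Case S we can take $T=P1_n$. In Case U we can take $T=\operatorname{diag}(t_1,\dots,t_n)$ with $t_i\in\{s,s^*\}$.

*Proof.* For a monomial $a_nt_na_{n-1}\cdots a_1t_1a_0$, take $Z_0=0$, $Z_1=(0,\dots,0,a_n)$ and $Z_2=(a_0,0,\dots,0)^{\mathsf T}$. Let $N_{i+1,i}=a_i$, with all other entries zero. In Case S use $t_i=P$.

Multiplying by scalar columns and rows places the monomial in any matrix position. Sums are obtained by taking direct sums of the matrices $N$ and of the matrices $T$. Constant terms go into $Z_0$. ∎

Formula (3.4) makes sense for *every* lower triangular $T\in M_n(D)$, because $(NT)^n=0$. It depends continuously on $T$.

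Given finitely many homogeneous linear equations with coefficients in $A$, a *solution* will mean a tuple of vectors satisfying them in some representation of $A$. The representation may vary with the solution.

**Lemma 3.3.** Consider such a system in $\nu$ unknowns. Let $Q_j(\omega)=\langle g_j\omega,\omega\rangle$ for $1\le j\le m$, where $g_j\in M_\nu(\mathbb C)$ are self-adjoint. Suppose no nonzero solution makes all the $Q_j$ vanish. Then there is a nonempty open set of $\lambda\in\mathbb R^m$ such that
$$\sum_j\lambda_jQ_j(\omega)<0\quad\text{for every nonzero solution }\omega .$$

*Proof.* Write the system as $R\omega=0$. By the GNS construction, the vector states of unit solutions are exactly the states of $M_\nu(A)$ that vanish on $R^*R$. These form a weak\*-compact convex set. Its image under evaluation at $(g_1,\dots,g_m)$ is a compact convex subset of $\mathbb R^m$, possibly empty, that misses $0$. Some linear functional is strictly negative on it. By compactness, so are all nearby functionals. ∎

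## 4. Eliminating the new element

**Theorem 4.1.** In Case S, the inclusion $A\subseteq D$ is reflecting.

*Proof.* Let $c+dze$ be left invertible. After moving $z$ along a short segment, we may assume that it is polynomial. Write $z=z(P1_n)$ as in (3.4). Let $k$ be the number of columns of $c$. Consider the following system over $A$, in the unknowns $(\zeta,\xi,\eta)\in H^k\oplus H^n\oplus H^n$:
$$
\begin{aligned}
\xi+\eta&=Z_2e\zeta+N\xi,\\
(c+dZ_0e)\zeta+dZ_1\xi&=0,\\
h_-\xi_i=0,\qquad h_+\eta_i&=0\qquad(1\le i\le n).
\end{aligned}\tag{4.1}
$$

*Step 1: a scalar certificate.* Suppose a solution has $\langle\xi_j,\eta_i\rangle=0$ for all $i,j$. By Lemma 3.1, its representation extends to $D$ with $P\xi_i=\xi_i$ and $P\eta_i=0$.

Put $\mu=\xi+\eta$, so that $\xi=P\mu$. The first equation gives $\mu=(1-NP)^{-1}Z_2e\zeta$. The second then reads $(c+dze)\zeta=0$. Thus $\zeta=0$, so $\mu=0$ and $\xi=\eta=0$.

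Apply Lemma 3.3 to the real and imaginary parts of the forms $\langle\xi_j,\eta_i\rangle$. We obtain a nonempty open set of $C\in M_n(\mathbb C)$ such that
$$\operatorname{Re}\langle C\xi,\eta\rangle<0\quad\text{for every nonzero solution of (4.1).}\tag{4.2}$$

*Step 2: a triangular path from $0$ to $1$.* By Gaussian elimination, a matrix whose lower-right principal minors are all nonzero factors as
$$C=L_1^*L_2,$$
where $L_1,L_2$ are lower triangular and $L_1$ has ones on the diagonal. Such matrices are dense, so we can choose one satisfying (4.2). After a small perturbation of $L_2$, we may also assume that its diagonal entries $\lambda_1,\dots,\lambda_n$ are not real.

For $t\in[0,1]$, the lower triangular matrix
$$\Delta(t)=tL_2^{-1}+(1-t)L_1^{-1}$$
has diagonal entries $t\lambda_i^{-1}+1-t\ne0$, so it is invertible. Define $\alpha(t)=tL_2^{-1}\Delta(t)^{-1}$. Then $\alpha$ is a continuous path of lower triangular matrices, and
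$$\alpha(0)=0,\qquad \alpha(1)=1,\qquad 1-\alpha(t)=(1-t)L_1^{-1}\Delta(t)^{-1}.$$

*Step 3: substitution.* Let $\mathcal I$ be the convex set of positive contractions $b\in D$ with $bh_+=h_+$ and $bh_-=0$. For $b\in\mathcal I$, entrywise functional calculus gives a lower triangular matrix $T=\alpha(b)\in M_n(D)$. We claim that $c+dz(T)e$ is left invertible.

Suppose it kills a vector $\zeta$ in some representation of $D$. Put
$$\mu=(1-NT)^{-1}Z_2e\zeta,\qquad \xi=T\mu,\qquad \eta=(1-T)\mu,\qquad \omega=\Delta(b)^{-1}\mu .$$
The first two equations of (4.1) hold by construction. Scalar matrices commute with $b1_n$, so
$$\xi=bL_2^{-1}\omega,\qquad \eta=(1-b)L_1^{-1}\omega .$$
Since $h_-b=0$ and $h_+(1-b)=0$, the remaining equations of (4.1) hold as well. But
$$\langle C\xi,\eta\rangle=\langle L_2\xi,L_1\eta\rangle=\langle b\omega,(1-b)\omega\rangle\ge0 .$$
By (4.2), the solution is zero. Hence $\zeta=0$, and (F) proves the claim.

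*Step 4: the path.* By (3.2) and (3.3), both $P$ and $a=(1+y)/2\in A$ belong to $\mathcal I$. Put
$$z_t=z\big(\alpha((1-t)P+ta)\big).$$
Since $P$ is a projection, $\alpha(P)=P1_n$, so $z_0=z$. The matrix $z_1$ is over $A$. By Step 3, every $c+dz_te$ is left invertible. ∎

The next lemma is needed only for the assertion about $K_1$.

**Lemma 4.2.** In Case S, the map $K_*(A)\to K_*(D)$ is injective.

*Proof.* If $h$ is invertible, then $D=A$. Otherwise choose a representation $\pi$ of $A$ on $H$ and a unit vector $\xi\in\ker\pi(h)$. By Lemma 3.1 there is an admissible $S$ with $S\xi=\xi$.

Let $H'=\mathbb C\oplus H=(\mathbb C\oplus\mathbb C\xi)\oplus\xi^\perp$. Define $\theta:D\to A\otimes_{\min}B(H')$ by
$$\theta(a)=a\oplus(1\otimes\pi(a)),\qquad
\theta(s)=\begin{pmatrix}y&\sqrt{1-y^2}\\ \sqrt{1-y^2}&-y\end{pmatrix}\oplus(1\otimes S|_{\xi^\perp}).$$
The element $\theta(s)$ is admissible because $y|h|=h$ and $y^2|h|=|h|$.

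Define a nonunital homomorphism $\theta'$ by $\theta'(a)=0\oplus(1\otimes\pi(a))$ and $\theta'(s)=0\oplus(1\otimes S)$. The two maps agree modulo $A\otimes\mathcal K(H')$. So they form a quasihomomorphism and induce a map $K_*(D)\to K_*(A)$ [C]. On $A$, the map $\theta$ is the orthogonal sum of $\theta'$ and a corner embedding. The induced map is therefore a left inverse of $K_*(A)\to K_*(D)$. ∎

**Theorem 4.3.** In Case U, let $p,q\in M_k(A)$ be projections with $p\precsim q$ over $D$. Then $p\oplus1_n\precsim q\oplus1_n$ over $A$ for some $n$.

*Proof.* Choose a polynomial matrix $z$ with $\binom{1-p}{qz}$ left invertible, and write it as in (3.4). For $\xi,\eta\in H^n$ define $\mu,\mu'\in H^n$ by
$$(\mu_i,\mu_i')=(\xi_i,\eta_i)\ \text{ if }t_i=s,\qquad(\mu_i,\mu_i')=(\eta_i,\xi_i)\ \text{ if }t_i=s^*.$$
Consider the following system in $(\zeta,\xi,\eta)$:
$$
\begin{gathered}
(1-p)\zeta=0,\qquad |h|\xi_i=h^*\eta_i\quad(1\le i\le n),\\
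q(Z_0\zeta+Z_1\mu')=0,\qquad \mu-N\mu'-Z_2\zeta=0.
\end{gathered}\tag{4.3}
$$

Suppose a solution has $\langle\xi_j,\xi_i\rangle=\langle\eta_j,\eta_i\rangle$ for all $i,j$. Lemma 3.1 gives a representation of $D$ in which $\mu'=T\mu$. Then $\mu=(1-NT)^{-1}Z_2\zeta$ and $qz\zeta=0$. Hence $\zeta=0$, and the solution is zero.

By Lemma 3.3, there is a self-adjoint $C\in M_n(\mathbb C)$ with
$$\langle C\xi,\xi\rangle-\langle C\eta,\eta\rangle<0\quad\text{for every nonzero solution of (4.3).}\tag{4.4}$$
Let $\Pi$ be the spectral projection of $C$ for $[0,\infty)$. For $\omega\in H^n$ substitute
$$\xi=\Pi\omega+y^*(1-\Pi)\omega,\qquad \eta=y\Pi\omega+(1-\Pi)\omega .$$
By (3.2), $|h|\xi_i=h^*\eta_i$. Also $\omega=\Pi\xi+(1-\Pi)\eta$, and
$$\langle C\xi,\xi\rangle-\langle C\eta,\eta\rangle
=\langle C_+(1-y^*y)\omega,\omega\rangle+\langle C_-(1-yy^*)\omega,\omega\rangle\ge0 .$$

With this substitution, the map
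$$\Phi(\zeta,\omega)=\big(q(Z_0\zeta+Z_1\mu'),\ \mu-N\mu'-Z_2\zeta\big)$$
is given by a matrix $\Phi\in(q\oplus1_n)M_{k+n}(A)$. By (4.4), it is injective on the range of $p'=p\oplus1_n$ in every representation.

Applying (F) to $\binom{1-p'}{\Phi}$ shows that $p'\Phi^*\Phi p'$ is invertible in $p'M_{k+n}(A)p'$. The polar part of $\Phi p'$ therefore lies in $M_{k+n}(A)$ and gives $p\oplus1_n\precsim q\oplus1_n$. ∎

## 5. Keeping the algebra simple

In this section $A$ is separable, simple and infinite-dimensional. Fix one of the two cases.

Say that $(x',r')$ *refines* $(x,r)$ if the generator $s$ of $D(x',r')$ is admissible for $(x,r)$. There is then a surjection $D(x,r)\to D(x',r')$ fixing $A$ and $s$. For example, $(x,r')$ refines $(x,r)$ when $0<r'<r$.

**Lemma 5.1.** Let $A$ be represented on a separable Hilbert space, and let $S\in A''$ be admissible for $(x,r/2)$. There are contractions $y_n\in A$, self-adjoint in Case S, such that:

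- each $(y_n,1/2)$ refines $(x,r)$;
- the contractions $w_n=2(y_n)_{1/2}$ satisfy $w_n\to S$ and $|w_n|\to1$ strongly.

Note that the defining relation of $D(y_n,1/2)$ is $s|w_n|=w_n$.

*Proof.* The representation is faithful, since $A$ is simple. Let $x=v|x|$ be the polar decomposition in $A''$. Choose a continuous $\varphi:[0,\infty)\to[0,1]$ equal to $0$ on $[0,r/2]$ and to $1$ on $[r,\infty)$. Put $f=\varphi(|x|)$ and $g=\varphi(|x^*|)$. Then $vf\in A$, and admissibility gives $Sf=vf$ and $SfS^*=g$.

By Kaplansky's density theorem, there are contractions $k_n\in A$, self-adjoint in Case S, converging \*-strongly to $S$. Set
$$y_n=vf+(1-g)^{1/2}k_n(1-f)^{1/2}
=\begin{pmatrix}g^{1/2}&(1-g)^{1/2}\end{pmatrix}\begin{pmatrix}v&0\\0&k_n\end{pmatrix}\begin{pmatrix}f^{1/2}\\(1-f)^{1/2}\end{pmatrix}.$$
These are contractions in $A$, self-adjoint in Case S. They converge \*-strongly to $Sf+S(1-f)=S$. By functional calculus, $w_n\to S$ and $|w_n|\to1$ strongly.

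Since $f|x_r|=|x_r|$, we have $y_n|x_r|=x_r$. Hence $|x_r|(1-y_n^*y_n)|x_r|=0$, which gives $|y_n||x_r|=|x_r|$. It follows that $|w_n||x_r|=|x_r|$ and $w_n|x_r|=x_r$. So $s|w_n|=w_n$ implies $s|x_r|=x_r$. ∎

**Lemma 5.2.** For every $b\in D(x,r)$ there is a refinement of $(x,r)$ for which the image of $b$ is either zero or full.

*Proof.* We may assume that the image of $b$ in $D(x,r/3)$ is nonzero. Fix an irreducible representation $\pi$ of $A$ on $H$, and identify $A$ with $\pi(A)$. Write $b[\rho,S]$ for the image of $b$ under a representation $(\rho,S)$.

*Step 1: some $S\in B(H)$ is admissible for $(x,r/2)$ and has $b[\pi,S]\ne0$.*

Choose a representation $(\rho,S_0)$ of $D(x,r/3)$ on a separable Hilbert space with $b[\rho,S_0]\neq0$. Both $\rho$ and $\pi$ are faithful on $A$, and their images contain no nonzero compact operators. By Voiculescu's theorem [Vo], there are unitaries $U_n$ such that $\rho_n=U_n\rho(\cdot)U_n^*$ converges to $\pi$ pointwise in norm. Put $S_n=U_nS_0U_n^*$.

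Write $x=v|x|$ in $B(H)$, and put
$$E=\chi_{(r/2,\infty)}(|x|),\qquad W=vE,\qquad F=WW^*.$$
We have $\|(S_n-v)(|x|-r/3)_+\|\to0$. Since $(|x|-r/3)_+$ is invertible on $EH$, this gives $\|S_nE-W\|\to0$. As $S_n$ is unitary, $\|W^*S_n-E\|\to0$, and so $\|FS_n-W\|\to0$. Therefore
$$S_n'=W+(1-F)S_n(1-E)\quad\text{satisfies}\quad\|S_n'-S_n\|\to0 .$$

For large $n$, the operator $S_n'$ is invertible, and $|S_n'|E=E$. Its unitary polar part $S_n''$ satisfies $S_n''E=W$ and $\|S_n''-S_n\|\to0$. In Case S we have $E=F$ and $W=W^*$, so $S_n''$ is self-adjoint. Thus $S''_n$ is admissible for $(x,r/2)$.

Approximating $b$ by polynomials shows that $\|b[\pi,S_n'']-b[\rho_n,S_n]\|\to0$. The second operator has constant nonzero norm. Take $S=S_n''$ for a large $n$.

*Step 2: fullness.*

Since $A''=B(H)$, Lemma 5.1 applies to $S$ and gives $y_n$ and $w_n$. Suppose that for every $n$ the image of $b$ in $D(y_n,1/2)$ is not full. Then $b$ vanishes in a nonzero quotient $Q_n$ of $D(y_n,1/2)$.

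Because $A$ is simple, it embeds in $Q_n$. Extend a vector state of $\pi$ to $Q_n$ and take its GNS representation. This gives a representation $(\pi_n,T_n)$ of $D(y_n,1/2)$ on a space $H_n\supseteq H$, such that $\pi_n$ restricts to $\pi$ on $H$ and $b[\pi_n,T_n]=0$.

For $\xi\in H$,
$$\|T_n\xi-w_n\xi\|=\|T_n(1-|w_n|)\xi\|=\|(1-|w_n|)\xi\|\to0 .$$
Hence $\|T_n\xi-S\xi\|\to0$. Applying this to $S^*\xi$ gives $\|T_n^*\xi-S^*\xi\|\to0$. Induction on the length of a word, followed by approximation, now gives
$$\|b[\pi_n,T_n]\xi-b[\pi,S]\xi\|\to0\qquad(\xi\in H).$$
So $b[\pi,S]=0$, contradicting Step 1. ∎

**Proposition 5.3.** There is a sequence of successive refinements $(x^{(j)},r_j)$ of $(x,r)$ such that
$$D_\infty=\varinjlim D(x^{(j)},r_j)$$
is simple. If $A$ has a unique tracial state, we can arrange that $D_\infty$ has a unique tracial state.

*Proof.* Let $(b_j)$ be dense in $D(x,r)_+$. At step $j$, use Lemma 5.2 to make the image of $(b_j-\frac12)_+$ zero or full. Both properties persist under later refinements. The limit $D_\infty$ is a quotient of $D(x,r)$ and contains $A$.

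Let $I$ be a nonzero closed ideal of $D_\infty$. Choose a positive $b\in I$ of norm one, and choose $j$ such that the image of $b_j$ is at distance less than $1/2$ from $b$. The image of $(b_j-\frac12)_+$ is then nonzero and lies in $I$. It is full, so $I=D_\infty$.

Now suppose $A$ has a unique tracial state $\tau$. The finite von Neumann algebra $\pi_\tau(A)''$ contains an admissible operator for every pair: extend the polar part $v$ to a unitary, using $v+1-v^2$ in Case S. So every algebra in the sequence has a tracial state, and so does the limit.

After step $j$, insert one more refinement by applying Lemma 5.1 in the representation $\pi_\tau$. It gives a contraction $w^{(j)}\in A$ with
$$s|w^{(j)}|=w^{(j)},\qquad \tau\big((1-|w^{(j)}|)^2\big)<1/j .$$
Any tracial state $\tau'$ on $D_\infty$ restricts to $\tau$, so $\|s-w^{(j)}\|_{2,\tau'}\to0$. The value of $\tau'$ on a word in $A$, $s$ and $s^*$ is thus the limit of the values of $\tau$ on the same word with $w^{(j)}$ in place of $s$. Hence $\tau'$ is unique. ∎

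## 6. Proofs of Theorems A and B

If $A$ is finite-dimensional, take $B=A$. Assume from now on that it is not.

**Proof of Theorem A.** We construct separable algebras $A=B_0\subseteq B_1\subseteq\cdots$. At stage $n$ we treat one pair $(x,r)$ with $x=x^*\in B_n$. Let $B_{n+1}$ be the algebra $D(x,r)$ of Case S, formed over $B_n$. If $A$ is simple, use instead its simple quotient $D_\infty$ from Proposition 5.3.

By a diagonal enumeration, arrange that for every $m$ we eventually treat all pairs $(x,1/j)$ with $j\geq1$ and $x$ in a countable dense subset of $(B_m)_{\rm sa}$. Let $B=\varinjlim B_n$. By (3.1), $B$ has real rank zero. It is separable, and it is simple if all the $B_n$ are.

By Theorem 4.1 and Lemma 2.2, the inclusion $A\subseteq B$ is reflecting. Proposition 2.3 gives all the assertions except injectivity on $K_1$. That follows from Lemma 4.2 and continuity of $K$-theory. ∎

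**Proof of Theorem B.** Say that an inclusion $A'\subseteq A''$ of C\*-algebras has *property (K)* if every class in $K_0(A')$ that becomes positive in the larger algebra is already positive. This property passes to compositions, and to inductive limits as in Lemma 2.2.

A class $[q]-[p]$ is positive exactly when $p\oplus1_m\precsim q\oplus1_m$ for some $m$. So the inclusion into $D(x,r)$ has (K) in both cases: by Theorem 4.1 and Proposition 2.3(a) in Case S, and by Theorem 4.3 in Case U. Hence the inclusion into $D_\infty$ has (K).

If the initial algebra is stably finite, then so is $D_\infty$. Otherwise there is a nonzero projection $f$ over $D_\infty$ with $[f]=0$ in $K_0$. By simplicity $[1]\le m[f]=0$ for some $m$. By (K), the class $-[1]$ is then positive over the initial algebra, contradicting stable finiteness.

We can therefore repeat the construction of Theorem A, now enumerating both Case S pairs for self-adjoint elements and Case U pairs for arbitrary elements. Every stage is simple and stably finite.

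By (3.1), the limit $B$ has real rank zero and stable rank one. The inclusion $A\subseteq B$ has (K). Since $K_0(A)_+\cap-K_0(A)_+=\{0\}$, the map on $K_0$ is also injective. If $A$ has a unique tracial state, Proposition 5.3 lets us keep this property at every stage, and hence in the limit. ∎

## 7. Proof of Corollary C

**(1)** Rørdam constructed a separable simple unital C\*-algebra with an infinite projection and a nonzero finite projection [R1, Theorem 6.10 and Corollary 7.1]. Apply Theorem A. The finite projection remains finite and the infinite one remains infinite. So $B$ is neither stably finite nor purely infinite.

**(2)** Take $B$ from (1), and let $p\ne0$ be a finite projection. By simplicity, some multiple of $[p]$ dominates an infinite projection. Thus $n[p]=n[p]+f$ for some $n$ and some nonzero $f\in V(B)$. The same equation holds for all larger $n$, but it fails for $n=1$.

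Let $m\ge1$ be the largest integer for which it fails. Put $a=m[p]$ and $b=m[p]+f$. Then $a\ne b$, while $2a=a+b=2b$ because $2m>m$. Unital C\*-algebras of real rank zero are exchange rings [AGOP, Theorem 7.2], and unital simple C\*-algebras are simple as rings.

**(3)** Villadsen [V2] constructed separable simple unital AH algebras of arbitrarily large stable rank. They are stably finite. Apply parts 2 and 3 of Theorem A.

**(4)** Villadsen [V3] constructed a separable simple unital AH algebra $A$ for which $U(A)\to K_1(A)$ is not surjective. By part 4 of Theorem A, the isomorphism $K_1(A)\to K_1(B)$ carries the image of $U(A)$ onto the image of $U(B)$.

**(5)** We use an algebra of the type introduced in [V2], and include the short construction. Fix $k\ge2$. Let $X_1=\mathbb{CP}^k$, with tautological line bundle $\gamma_1$. Let $E_1$ be the trivial line bundle, and let $G_1=\gamma_1^{\oplus k}$.

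Given $X_n$, $E_n$ and $G_n$, choose a nonempty finite set $F_n\subseteq X_n$ whose image in each $X_j$, $j\le n$, is $1/n$-dense. Put $m_n=|F_n|\operatorname{rank}E_n$ and $X_{n+1}=X_n\times\mathbb{CP}^{km_n}$. Let $\gamma_{n+1}$ be the tautological bundle of the new factor. Omitting pullbacks, set
$$E_{n+1}=E_n\oplus\bigoplus_{t\in F_n}(E_n)_t\otimes\gamma_{n+1},\qquad G_{n+1}=G_n\oplus\gamma_{n+1}^{\oplus km_n}.$$
Let $A_n$ be the algebra of endomorphisms of $E_n$, and let $A=\varinjlim A_n$ under the embeddings
$$f\longmapsto f\oplus\bigoplus_{t\in F_n}f(t)\otimes1 .$$

Every nonzero element of $A_j$ eventually vanishes nowhere, so $A$ is simple. The point-evaluation summands contribute the same amount to every tracial state. Hence restriction from $A_{n+1}$ to $A_n$ multiplies the distance between two tracial states by at most $(1+|F_n|)^{-1}\le\frac12$. So $A$ has a unique tracial state.

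Let $q$ be a projection over $A_1=C(X_1)$ representing $G_1$. Under the identification $K_0(A_n)=K^0(X_n)$, the classes $[1]$ and $[q]$ correspond to $[E_n]$ and $[G_n]$.

Put $g=[q]-[1]$. If $g$ were positive in $K_0(A)$, then $[G_n]=[E_n\oplus E']$ for some $n$ and some bundle $E'$. The top Chern class of $G_n$ generates the top cohomology of $X_n$. The top Chern class of $E_n\oplus E'$ is zero, because $E_n$ has a trivial line summand. So $g$ is not positive.

Over a finite complex of dimension $d$, a bundle embeds in any bundle whose rank exceeds its own by at least $d/2$ [H, Chapter 9]. Applying this on $X_1$ shows that $kg$ is positive, and that $(N+1)[1]\le N[q]$ in $V(A_1)$ for large $N$. Also $kg\ne0$, since its trace is $k(k-1)$.

Apply Theorem B. In the resulting algebra $B$ we have $kg>0$ but $g\not\ge0$, so $K_0(B)$ is not weakly unperforated. Moreover $(N+1)[1]\le N[q]$ but $1\not\precsim q$. So $B$ fails strict comparison, even for projections. ∎

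**Remark.** The last example shows that real rank zero alone gives no dimension reduction of the kind proved in [GJLP]. The inclusion $C(\mathbb{CP}^k)\to B$ is not a pointwise limit of homomorphisms that factor through finite direct sums of algebras $pM_m(C(Y))p$, with $Y$ a finite complex of dimension at most $2k-2$. In any such algebra, the rank of the image of $q$ exceeds that of the unit by at least $k-1$. Thus $1\precsim q$ holds there, and it would then hold in $B$.
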